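\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\Def}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathfrak e}
\newcommand{\GL}{\operatorname{GL}_2^+(\R)}
\newcommand{\Teich}{\mathrm{Teich}}
\DeclareMathOperator{\dist}{dist}

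\setlist[enumerate,1]{label=(\roman*),ref=(\roman*),leftmargin=2.3em,
  itemsep=.35em,topsep=.45em}
\numberwithin{equation}{section}

\title[Totally geodesic submanifolds for K\"ahler metrics on $\M_{g,n}$]
{Algebraicity and finiteness of totally geodesic submanifolds for
K\"ahler metrics on pointed moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h$ be a K\"ahler metric on $\M_{g,n}$ that agrees with the
Teichm\"uller metric up to a factor of logarithmic growth at the boundary.
The Weil--Petersson, K\"ahler--Einstein, Bergman and McMullen metrics are
examples. We prove that every closed complex submanifold of Teichm\"uller
space that has positive dimension and is totally geodesic for $h$ covers an
algebraic subvariety of $\M_{g,n}$, and that only finitely many
subvarieties arise. For the K\"ahler--Einstein and Bergman metrics, every
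totally geodesic complex germ extends to such a submanifold.

The main step is a splitting criterion with no algebraicity or invariance
hypothesis: a complete complex submanifold of Teichm\"uller space is
Teichm\"uller totally geodesic if and only if its cotangent
Kodaira--Spencer map has a holomorphic splitting of logarithmic growth.
\end{abstract}
\maketitle

\section{Introduction}

Besides the Teichm\"uller metric, the moduli space $\M_{g,n}$ carries many
K\"ahler metrics. Among them are the Weil--Petersson (WP) metric, the
complete K\"ahler--Einstein metric, the Bergman metric, McMullen's metric
\cite{McMullen}, and the Ricci metric studied in \cite{LSY}. The fixed
locus of a finite group of mapping classes in the Teichm\"uller space
$\T_{g,n}$ is a totally geodesic complex submanifold for all of them. We
ask how many other totally geodesic complex submanifolds such a metric
can have.

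For the Teichm\"uller metric, a totally geodesic disk passes through every
point in every direction, and almost all of these disks are dense in
$\M_{g,n}$. In complex dimension at least two, Wright proved that totally
geodesic submanifolds cover algebraic subvarieties and that these are
finite in number \cite{Wright}. Jia showed that those of dimension at
least three are covering constructions \cite{Jia}.

For the WP metric, Serv\'an proved that totally geodesic subvarieties are
locally rigid \cite{Servan}. Hu and Zuo proved that there are only finitely
many totally geodesic algebraic curves \cite{HZ}, and Hu, Li, Zhang and
Zuo extended this to algebraic submanifolds of all dimensions \cite{HLZZ}.
These results assume algebraicity. The finiteness of curves also rests on
the exact boundary asymptotics of the WP metric, which force parallel
cylinders to have equal heights. We know of no corresponding result for
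the other metrics above.

In this paper we show that algebraicity is automatic, and that finiteness
does not depend on the choice of the K\"ahler metric. Assume $3g-3+n>0$.
For an essential simple closed curve $\gamma$ on a punctured surface
$X\in\T_{g,n}$, let $m_\gamma$ be the largest modulus of an embedded
annulus with core $\gamma$, and put
\[
 \mm(X)=2+\max_\gamma m_\gamma .
\]
This is a proper function on $\M_{g,n}$. Near the boundary it is
comparable to $\max_i\log(1/|t_i|)$, where the $t_i$ are plumbing
coordinates. We call a smooth K\"ahler metric $h$ on $\T_{g,n}$
\textbf{moderate} if, for some $A$,
\begin{equation}\label{eq:moderate}
 \mm^{-A}\|v\|_{\Teich}\leq\|v\|_h\leq\mm^{A}\|v\|_{\Teich}
 \qquad\text{for all tangent vectors }v.
\end{equation}
The WP metric is moderate by \cite{Masur}. The other metrics listed above
are even bi-Lipschitz to the Teichm\"uller metric
\cite{McMullen,LSY,Yeung}.

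A \textbf{complete complex submanifold} is a holomorphic immersion
$\iota:N\to\T_{g,n}$ of a connected manifold of positive dimension such
that the pullback of the Teichm\"uller norm is complete. Closed
submanifolds and lifts of closed immersed subvarieties of $\M_{g,n}$ are
examples. We do not assume that $\iota(N)$ is closed, or that any mapping
class preserves it.

\begin{maintheorem}\label{thm:finiteness}
Let $h$ be a moderate K\"ahler metric on $\T_{g,n}$ that is invariant
under the mapping class group. Every complete complex submanifold that is
totally geodesic for $h$ covers a closed algebraic subvariety of
$\M_{g,n}$, and only finitely many subvarieties arise in this way.
\end{maintheorem}

For the WP metric this includes the finiteness theorems of
\cite{HZ,HLZZ}. For a complete real-analytic metric, completeness of the
submanifold can be dropped. In particular we obtain the following local
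statement.

\begin{corollary}\label{cor:germs}
Equip $\T_{g,n}$ with its K\"ahler--Einstein metric or its Bergman metric.
There are finitely many closed algebraic subvarieties of $\M_{g,n}$ such
that every positive-dimensional germ of a totally geodesic complex
submanifold is a germ of a lift of one of them. They are Teichm\"uller
totally geodesic, and those of dimension at least three are covering
constructions.
\end{corollary}

Some growth condition is needed in Theorem~\ref{thm:finiteness}. For the
Euclidean metric on $\M_{0,n}\subset\C^{n-3}$, every affine subspace is
totally geodesic. The theorem concerns complex submanifolds only, and it
does not identify the finite list belonging to a given metric.

We deduce Theorem~\ref{thm:finiteness} from a structural result. Let
$Q(X)=T_X^*\T_{g,n}$ be the space of integrable holomorphic quadratic
differentials, with the norm $\|q\|=\int_X|q|$ dual to the Teichm\"uller
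norm. A closed complex submanifold is \textbf{Teichm\"uller totally
geodesic} if it contains every Teichm\"uller disk tangent to it.

\begin{maintheorem}\label{thm:structure}
Let $h$ be a moderate K\"ahler metric on $\T_{g,n}$, and let $N$ be a
complete complex submanifold that is totally geodesic for $h$. Then:
\begin{enumerate}
\item\label{it:teich}
$N$ is closed, embedded and Teichm\"uller totally geodesic.
\item\label{it:normal}
The $h$-orthogonal complement of $T_XN$ is the annihilator of the
differentials $q\in Q(X)$ that generate Teichm\"uller disks in $N$.
\item\label{it:curve}
If $h$ is invariant under the mapping class group and $\dim N=1$, then $N$
covers one of finitely many Teichm\"uller curves determined by $h$.
\end{enumerate}
\end{maintheorem}

The first two parts come from a splitting criterion. Van de Ven
characterized linear subspaces of projective space by the splitting of the
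tangent sequence \cite{VdV}. M\"oller and Viehweg gave a logarithmic
analogue for Kobayashi geodesics in $\mathcal A_g$ \cite{MV}. The analogue
for $\M_{g,n}$ was proved for algebraic curves in
\cite[Theorem~C]{HZ} and for algebraic submanifolds in
\cite[Theorem~A]{HLZZ}. We prove it for arbitrary complete submanifolds.

\begin{maintheorem}\label{thm:splitting}
For a complete complex submanifold $\iota:N\to\T_{g,n}$, the following are
equivalent:
\begin{enumerate}
\item\label{it:geodesic}
$\iota$ is a closed embedding with Teichm\"uller totally geodesic image.
\item\label{it:split}
The cotangent Kodaira--Spencer map $\kappa:\iota^*Q\to\Omega_N^1$ has a
holomorphic right inverse $\beta$ whose operator norm satisfies
$\|\beta\kappa\|\leq\mm^A$ for some $A$.
\end{enumerate}
In this case $\beta$ is unique: $\beta\eta$ is the element of least norm in
$\kappa^{-1}(\eta)$.
\end{maintheorem}

By Wright's theorem, \ref{it:split} forces $N$ to be algebraic as soon as
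$\dim N\geq2$. For $\dim N=1$, Theorem~\ref{thm:splitting} is an analogue
of Lempert's theorem that stationary disks in a strongly convex domain are
complex geodesics \cite{Lempert}. The bound cannot be omitted, since
$\T_{g,n}$ is Stein and so every closed submanifold has some holomorphic
splitting.

The proof is organized as follows. As in \cite{HLZZ}, we show that
$\|\beta\kappa\|=1$ by applying the second variation of the area where this
norm is largest. Section~\ref{sec:variation} contains the variational
formulas. The difficulty is that the supremum may be approached only at
the boundary of moduli space. In \cite{HLZZ} this is excluded using the
compact boundary strata of a projective compactification of $N$, which we
do not have. Instead, in Section~\ref{sec:barrier}, we construct a barrier
function on the space of all quadratic differentials. It plays the role of
the Eskin--Masur function \cite{EM}, but it applies to holomorphic disks
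that are only approximately Teichm\"uller disks.
Section~\ref{sec:characterization} proves Theorem~\ref{thm:splitting}. In
Section~\ref{sec:finiteness} we apply the theorem of
Eskin--Mirzakhani--Mohammadi \cite{EMM} to the $h$-geodesic disks. The
K\"ahler condition gives a flow-invariant norm transverse to these disks,
and we show that such a norm exists only on closed orbits. This proves
Theorems~\ref{thm:structure} and \ref{thm:finiteness}.
Appendix~\ref{app:flat} contains two lemmas on flat metrics.

\section{The second variation of the area}\label{sec:variation}

In Sections~\ref{sec:variation} and \ref{sec:barrier} we take $n=0$ and
$g\geq2$. For a function $F_t$ of a complex parameter $t$, put
\[
 \Delta_rF=\frac1{r^2}\left(\frac1{2\pi}\int_0^{2\pi}
 F_{re^{i\vartheta}}\,d\vartheta-F_0\right).
\]
Then $\Delta_rF\geq0$ if $F$ is subharmonic, and
$\Delta_rF\leq\Delta_rG$ if $F\leq G$ with equality at $t=0$.

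\begin{definition}[Test disks]\label{def:test}
A \textbf{test disk} is a germ at $t=0$ of a holomorphic family
$X_t\in\T_g$, $0\neq q_t\in Q(X_t)$, such that the derivative of $X_t$ at
$0$ has Teichm\"uller norm one. We write $(X,q)=(X_0,q_0)$.
\end{definition}

The derivative is represented by $\mu=\overline\phi/|\phi|$ for some
$\phi\in Q(X)$. Since the projection from Beltrami coefficients to $\T_g$
is a holomorphic submersion, there are quasiconformal maps $w_t:X\to X_t$
whose coefficients $\mu_t=t\mu+O(t^2)$ are holomorphic in $t$ with values
in $L^\infty$. For each $x\in X$, the point $w_t(x)$ is a holomorphic
section of the universal curve; see \cite{Nag}. In a flat coordinate $z$
of $q$, write
\[
 w_t^*q_t=a_t\,(dz+\mu_t\,d\overline z)^2,\qquad a_0=1 .
\]
In the coordinate $\zeta$ of the Bers fiber space,
$q_t=f(t,\zeta)\,d\zeta^2$ with $f$ holomorphic, and
\begin{equation}\label{eq:bers}
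 a_t\,q=f\bigl(t,w_t(\zeta)\bigr)\,(\partial w_t)^2\,d\zeta^2 .
\end{equation}
By \cite{AB}, $t\mapsto a_t$ is therefore holomorphic with values in
$L^1(|q|)$. Its Taylor series converges almost everywhere, so $a_t(x)$ is
holomorphic on a fixed disk for almost every $x$. Let $\dot a$ be its
derivative at $0$. By \eqref{eq:bers}, two test disks with the same
$(X,q,\mu,\dot a)$ are tangent at $t=0$.

Put $\nu=|q|$. Multiplying $q_t$ by a holomorphic unit, we always
normalize a test disk so that
\[
 \|q\|=1,\qquad \int_X a_t\,d\nu=1\quad\text{for all }t .
\]
Its \textbf{defect} at radius $r$ is
\[
 \Def_r=\Delta_r\int_X|a_t|\,d\nu\geq0 .
\]
A Teichm\"uller disk, with its family $(dz+t\,d\overline z)^2$, has
$a_t=1$ and zero defect. Let $\rho_t\,\nu$ be the pullback under $w_t$ of
the probability measure $|q_t|/\|q_t\|$, and put
$H_t^2=\int(\sqrt{\rho_t}-1)^2\,d\nu$. Throughout, $o(1)$ refers to
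$r=|t|\to0$ on a fixed test disk.

\begin{lemma}\label{lem:variation}
On a test disk the following hold.
\begin{enumerate}
\item\label{it:area}
$\Delta_r\log\|q_t\|=-1+(1-o(1))\Def_r+o(1)$, and
$\Delta_r\log\|q_t\|\leq-1+\Def_r+o(1)$.
\item\label{it:pointwise}
$\Delta_r\log\bigl(\|q_t\|\rho_t(x)\bigr)\geq-1-o(1)$, uniformly for almost
every $x$.
\item\label{it:density}
$H_t=o(1)$, $\ \Delta_rH^2\leq4\Def_r+o(1)$, and
$\int|\Delta_r\rho|\,d\nu\leq2\Def_r+o(1)$.
\item\label{it:first}
$\frac14\int|\dot a|^2\,d\nu\leq\liminf_{r\to0}\Def_r$. In every flat
coordinate of $q$, we have $\partial\mu=\frac12\overline\partial\dot a$ in
the sense of distributions.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\mu|=1$ almost everywhere,
\[
 \|q_t\|\rho_t=|a_t|\,(1-|\mu_t|^2)=|a_t|\,\bigl(1-r^2+O(r^3)\bigr)
\]
uniformly on $X$. This gives \ref{it:pointwise}, because $\log|a_t(x)|$ is
subharmonic. Put $\varsigma_t=\int|a_t|\,d\nu-1$. Then
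$0\leq\varsigma_t=o(1)$ and $\Delta_r\varsigma=\Def_r$, while
$\log\|q_t\|=\log(1+\varsigma_t)-r^2+O(r^3)$. This gives \ref{it:area}.

We also have
\[
 \int\bigl(\sqrt{\rho_t}-\sqrt{|a_t|}\bigr)^2d\nu
 \leq\int\bigl|\rho_t-|a_t|\bigr|\,d\nu\leq\varsigma_t+O(r^3).
\]
The functions $|a_t(x)|$ and $|a_t(x)|^{1/2}$ are subharmonic. Hence
$\int\bigl|\Delta_r|a|\bigr|\,d\nu=\Def_r$ and
$\Delta_r\int(|a_t|^{1/2}-1)^2d\nu\leq\Def_r$. Together with the continuity
of $a_t$ in $L^1$, these estimates give \ref{it:density}.

The first part of \ref{it:first} is Fatou's lemma. For the second, let
$z_t$ be the composite of $w_t$ with a flat coordinate of $q_t$ depending
holomorphically on $t$. Then $(\partial z_t)^2=a_t$ and
$\overline\partial z_t=\mu_t\,\partial z_t$. Thus
$\partial\dot z=\dot a/2$ and $\overline\partial\dot z=\mu$.
\end{proof}

\begin{lemma}\label{lem:compact}
Consider a sequence of test disks for which $\mm(X)$ is bounded and
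$\int|\dot a|^2d\nu\to0$. Then $\bigl|\int_X\mu q\bigr|\to1$.
\end{lemma}

\begin{proof}
Take $\|\phi\|=1$. After changing markings, every subsequence has a further
subsequence along which $(X,q,\phi)$ converges. In flat coordinates of $q$
we have $\mu=\overline F/|F|$, where $F=\phi/q$. By
Lemma~\ref{lem:variation}\ref{it:first} and bounded convergence, the limit
satisfies $\partial\mu=0$. Then $F/|F|$ is holomorphic, so the limiting
meromorphic function $F$ is constant. Hence $|\int\mu q|=1$ in the limit.
\end{proof}

The bound on $\mm(X)$ matters here. On a degenerating surface, $F$ could
approach different constants on different components.

Now let $\iota:N\to\T_g$ be a holomorphic immersion and $\beta$ a
holomorphic right inverse of $\kappa$. Give $T^*N$ the quotient norm
\[
 |\eta|=\min\{\|\phi\|:\kappa\phi=\eta\}.
\]
The minimizer is unique, since the norm of $Q(X)$ is strictly convex.

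\begin{lemma}\label{lem:comparison}
Let $\eta\in T^*N$ with $\|\beta\eta\|=1$. There is a holomorphic germ
$\eta_t\in T^*N$ with $\eta_0=\eta$ such that $q_t=\beta\eta_t$ is a test
disk and
\[
 \Delta_r\log|\eta_t|\leq-1+o(1),\qquad \int_X\mu q=|\eta| .
\]
\end{lemma}

\begin{proof}
Let $\phi$ be the minimizer for $\eta$. By the Hahn--Banach theorem, some
$\mu$ with $\|\mu\|_\infty=1$ annihilates $\ker\kappa$ and satisfies
$\int\mu\phi=\|\phi\|$. Thus $\mu=\overline\phi/|\phi|$, and its class is
tangent to $N$. Since $\beta\eta-\phi\in\ker\kappa$, we get
$\int\mu\,\beta\eta=|\eta|$.

The Teichm\"uller disk of $\phi$ carries a holomorphic family $\phi'_t$
with $\|\phi_t'\|=(1-|t|^2)\|\phi\|$. As this disk is tangent to $N$, there
is a holomorphic family $\phi_t$ over a germ in $N$ with the same $1$-jet
as $\phi'_t$. The area is a $C^1$ function on the space of nonzero
differentials \cite{Royden}, so
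\[
 \log\|\phi_t\|=\log\|\phi'_t\|+\operatorname{Re}(ct^2)+o(r^2)
\]
for a constant $c$. Put $\eta_t=\kappa\phi_t$. Then
$|\eta_t|\leq\|\phi_t\|$ with equality at $0$, which gives the inequality.
Normalizing by a holomorphic unit does not change $\Delta_r\log|\eta_t|$.
\end{proof}

\section{A barrier function at the boundary}\label{sec:barrier}

In this section $C$ denotes constants that depend only on $g$. The barrier
depends on an auxiliary point $x\in X$, which moves along a test disk by
$w_t$.

\begin{proposition}\label{prop:barrier}
There are constants $C_*,c_*>0$, depending only on $g$, with the following
property. For every $\delta\in(0,1)$ there are constants $B,M$ and a
continuous function $V(X,q,x)$, invariant under mapping classes and under
rescaling of $q$, such that $0\leq V\leq C_*\mm(X)$. On every test disk,
the function $V_t(x)=V(X_t,q_t,w_t(x))$ satisfies
\begin{equation}\label{eq:barrier-all}
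 \Delta_rV(x)\leq C_*+B\Def_r+o(1).
\end{equation}
If $\mm(X)\geq M$ and $x$ has flat distance at least $\delta$ from the
zeros of $q$, then
\begin{equation}\label{eq:barrier-thin}
 \Delta_rV(x)\leq-c_*+B\Def_r+o(1).
\end{equation}
The terms $o(1)$ are uniform in $x$.
\end{proposition}

\subsection{Flat geometry of collars}

Fix $(X,q,x)$ and put $X^*=X\setminus\{x\}$. A \textbf{curve} is an
isotopy class of nontrivial, nonperipheral simple closed curves on $X^*$,
and $m_\gamma$ is now computed on $X^*$. Regard $x$ as an orbifold point of
order two. Let $\ell_\gamma$ be the translation length of $\gamma$ on the
orbifold universal cover, for the lifted flat metric. Concretely, there is
a regular cover $\widehat X\to X$ of degree eight, with quaternion deck
group, ramified to order two exactly over $x$. If $\gamma^j$ lifts, then
$j\ell_\gamma$ is the length of a flat geodesic homotopic to the lift.

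Every representative of $\gamma$ in $X^*$ has flat length at least
$\ell_\gamma$. Therefore the \textbf{depth} of $\gamma$ satisfies
\begin{equation}\label{eq:depth}
 d_\gamma:=\log\bigl(\|q\|/\ell_\gamma^2\bigr)\geq\log m_\gamma .
\end{equation}

Fix a large absolute constant $m_0$, and call $\gamma$ \textbf{short} if
$m_\gamma\geq m_0/2$. There are at most $3g-2$ short curves, and they are
disjoint. Remove from the hyperbolic surface $X^*$ the collars of the short
geodesics and the cusp neighborhood, all with boundary circles of length
one. The remaining components are the \textbf{pieces}. They have bounded
geometry and bounded diameter. The collar of $\gamma$ has modulus between
$2$ and $m_\gamma$.

Let $\varrho$ be the continuous conformal metric on $X$ that is hyperbolic
on the pieces, a flat cylinder on each collar, and a flat disk on the
filled cusp. Each $y\in X$ is the center of a conformal embedding
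$j_y:\D\to X$ with $j_y^*\varrho$ uniformly comparable to $|dz|$. Let
$\sigma(y)$ be the $|q|$-area of $j_y(\frac12\D)$. The compactness in
Lemma~\ref{lem:normal} gives
\begin{equation}\label{eq:harnack}
 |q|\leq C\sigma\varrho^2,\qquad
 |\log\sigma(y)-\log\sigma(y')|\leq C\bigl(1+\dist_\varrho(y,y')\bigr).
\end{equation}
It also shows that a path from $y$ leaving $j_y(\frac12\D)$ has flat
length at least $\sqrt{\sigma(y)}/C$. The next lemma is a variant of the
thick--thin estimates of Minsky and Rafi \cite{Minsky,Rafi}.

\begin{lemma}\label{lem:collar}
Let $\gamma$ be short, and let $P$ be a piece adjacent to its collar.
\begin{enumerate}
\item\label{it:annulus}
The collar contains an annulus of modulus one, with core $\gamma$, whose
area is at most $C\ell_\gamma^2$.
\item\label{it:adjacent}
If a short curve $\gamma'$ is also adjacent to $P$, then
$d_\gamma\leq d_{\gamma'}+Cm_\gamma$.
\item\label{it:root}
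If $P$ is adjacent to the cusp, then $x$ is within flat distance
$e^{Cm_\gamma}\ell_\gamma$ of a zero of $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the minimum of $\sigma$ on the collar is comparable to
$\ell_\gamma^2$. The circles of the collar have flat length at least
$\ell_\gamma$, so $\sigma\geq\ell_\gamma^2/C$ there by \eqref{eq:harnack}.

Conversely, choose a simple curve $\alpha$ in the union of the collar and
its adjacent pieces that meets $\gamma$ and is in minimal position with it
on $X^*$. The preimages of $\alpha$ and $\gamma$ in $\widehat X$ bound no
bigon. Indeed, an innermost one would cover either a bigon in $X^*$ or a
monogon. Hence the flat geodesic of a lift of $\gamma$ passes over some
$y\in\alpha$. It is not contractible, so its projection leaves
$j_y(\frac12\D)$, and $\sigma(y)\leq C\ell_\gamma^2$. Since $y$ is at bounded
$\varrho$-distance from the collar, the claim follows. With
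\eqref{eq:harnack} it gives \ref{it:annulus} and \ref{it:adjacent}.

For \ref{it:root}, let $R\subset X$ be the union of the filled cusp, the
collar, and the pieces adjacent to the collar. Its boundary curves are not
contractible in $X$, and its Euler characteristic is negative because
$g\geq2$. Thus $\pi_1(R,x)$ is a nonabelian subgroup of $\pi_1(X,x)$. By
\eqref{eq:harnack}, every point of $R$ is joined to $x$ within $R$ by a path
of flat length at most $L=e^{Cm_\gamma}\ell_\gamma$. So $\pi_1(R,x)$ is
generated by loops of length at most $3L$.

Suppose that no zero lies within distance $10L$ of $x$. The ball of radius
$10L$ about a lift of $x$ to the universal cover is then a Euclidean disk.
Near its center each generator acts by $z\mapsto\pm z+c$ with
$|c|\leq3L$. The sign is positive, since the action is free. The
generators therefore commute, a contradiction.
\end{proof}

\subsection{Three functions of a curve}

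Fix a smooth convex function $\theta$ with $\theta(s)=0$ for $s\leq0$ and
$\theta(s)=s-1$ for $s\geq2$. On a test disk we evaluate functions of
$(X,q,x,\gamma)$ at $(X_t,q_t,w_t(x),w_t(\gamma))$. All estimates below
hold for small $r$, uniformly in $x$ and $\gamma$.

\begin{lemma}\label{lem:md}
On a test disk, $|\log m_\gamma(t)-\log m_\gamma(0)|\leq3r$, and
\[
 \Delta_r\,\theta(m_\gamma-m_0)\leq C,\qquad
 \Delta_r\,d_\gamma\leq-1+\Def_r+o(1).
\]
The assertions about $m_\gamma$ also hold for curves on the closed surface.
\end{lemma}

\begin{proof}
The first bound is quasiconformal distortion. Miyachi proved that the
reciprocal $m_\gamma$ of extremal length is plurisuperharmonic on
Teichm\"uller space \cite{Miyachi}, so $\Delta_rm_\gamma\leq0$. If
$m_\gamma(0)\geq m_0+3$, then $\theta$ is affine on the relevant range.
Otherwise $|m_\gamma(t)-m_\gamma(0)|\leq Cr$, and we apply Taylor's formula
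with $\theta'\geq0$. Finally, $\log\ell_\gamma$ is subharmonic by
Lemma~\ref{lem:length}, applied to the family $\widehat X_t$. The last
bound follows from Lemma~\ref{lem:variation}\ref{it:area}.
\end{proof}

The negative term in the barrier will come from $d_\gamma$. We have no
uniform bound for its gradient, so we cannot cut it off directly. For this
purpose we introduce a more regular substitute.

An \textbf{admissible metric} for $\gamma$ is a Borel field $G$ of positive
semidefinite quadratic forms on $X$ such that all representatives of
$\gamma$ in $X^*$, outside a family of modulus zero, have $G$-length at
least one. We require its energy density $\ee=\frac12\operatorname{tr}G$,
which is an area form, to be integrable. Admissibility is preserved by
quasiconformal maps, since these preserve families of modulus zero and are
absolutely continuous on almost every curve \cite[\S28]{Vaisala}. Given
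$D>0$, put $k=e^{-D}$ and
\[
 \Psi(\ee,\rho)=\frac{\ee^2}{\rho+k\ee},\qquad
 f_\gamma=\log\left(1+\inf_G\int_X
 \Psi\Bigl(\ee,\frac{|q|}{\|q\|}\Bigr)\right).
\]
The integral makes sense because $\Psi$ is homogeneous of degree one.

\begin{lemma}\label{lem:f}
The function $f_\gamma$ is continuous in $(X,q,x)$. If $\gamma$ is short,
then
\begin{equation}\label{eq:f-depth}
 \min(d_\gamma,D)-C\leq f_\gamma\leq2d_\gamma+1 .
\end{equation}
On a test disk, $f_\gamma(t)\leq f_\gamma(0)+o(1)$ and
\begin{equation}\label{eq:f-laplace}
 \Delta_r\,\theta(f_\gamma-D/2)\leq C+Ce^{4D}\Def_r+o(1).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Comparison with the depth.}
The metric $G=|q|/\ell_\gamma^2$ gives the upper bound in
\eqref{eq:f-depth}. On the annulus of
Lemma~\ref{lem:collar}\ref{it:annulus}, every admissible metric has
$\int\ee\geq\frac12$. The Cauchy--Schwarz inequality then gives
$\int\Psi\geq(Ce^{-d_\gamma}+2k)^{-1}$, which is the lower bound.

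\emph{Variation.}
Fix an admissible $G$, and write area forms as densities with respect to
$\nu$. The energy density of $(w_t)_*G$, pulled back to $X$, is
\[
 \ee_t=\ee\,\frac{1+|\mu_t|^2-2\operatorname{Re}(b\mu_t)}{1-|\mu_t|^2}
 =:(1+\lambda_t)\,\ee ,
\]
where $|b|\leq1$ and $b$ is independent of $t$. Hence $|\lambda_t|\leq3r$
and $|\Delta_r\lambda|\leq3$. Direct differentiation gives
\[
 |\ee\Psi_\ee|,\ |\ee^2\Psi_{\ee\ee}|\leq2\Psi,\qquad
 |\Psi_\rho|,\ |\ee\Psi_{\rho\ee}|\leq2k^{-2}.
\]
Moreover, since $(1+k\ee)(\rho+k\ee)\geq k\ee(1+\rho)$,
\[
 \Psi(\ee,\rho)-\Psi(\ee,1)-\Psi_\rho(\ee,1)(\rho-1)
 =\frac{\ee^2(\rho-1)^2}{(1+k\ee)^2(\rho+k\ee)}
 \leq\frac{2(\sqrt\rho-1)^2}{k^2}.
\]
Evaluating $\Psi$ and its derivatives at $(\ee,1)$, we obtain
\begin{align*}
 \Psi(\ee_t,\rho_t)-\Psi
 ={}&\ee\Psi_\ee\,\lambda_t+\Psi_\rho\,(\rho_t-1)+O(r^2\Psi)\\
 &+k^{-2}\,O\bigl(r|\rho_t-1|+(\sqrt{\rho_t}-1)^2\bigr),
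\end{align*}
with absolute constants.

Put $I_t=\int\Psi(\ee_t,\rho_t)\,d\nu$ and $u_t=(I_t-I_0)/(1+I_0)$. We have
$\int|\rho_t-1|\,d\nu\leq2H_t$ and $k^{-2}rH_t\leq r^2+k^{-4}H_t^2$. So
Lemma~\ref{lem:variation}\ref{it:density} yields
\[
 |u_t|\leq C(r+k^{-2}H_t),\qquad
 \max(\Delta_ru,\ \Delta_ru^2)\leq C+Ck^{-4}\Def_r+o(1),
\]
uniformly in $G$. Now $f_\gamma(t)\leq\log(1+I_0)+u_t$, and
$\theta(s+u)\leq\theta(s)+\theta'(s)u+Cu^2$ with $0\leq\theta'\leq1$.
Letting $I_0$ tend to its infimum proves both assertions about test disks.

Finally, nearby triples $(X,q,x)$ are related by pointed diffeomorphisms
of small dilatation under which the area forms are close in $L^1$. The
bounds on $\Psi_\ee$ and $\Psi_\rho$ therefore give continuity.
\end{proof}

\subsection{Construction of the barrier}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
\emph{One curve.}
Let $\Lambda$ be a constant depending on $g$, to be fixed below. Take
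$D\geq10\log(1/\delta)$, and large in terms of $g$. For short $\gamma$ put
\begin{equation}\label{eq:chi}
 \chi_\gamma=\min\bigl\{\Lambda\,\theta(m_\gamma-m_0),\ \ d_\gamma,\ \
 4\,\theta(f_\gamma-D/2)+\max(d_\gamma-D,0)\bigr\},
\end{equation}
and put $\chi_\gamma=0$ otherwise. This function is nonnegative and
vanishes when $m_\gamma\leq m_0$, so it is continuous. By
\eqref{eq:f-depth}, the third entry is larger than $d_\gamma$ whenever
$d_\gamma\geq D$.

On a test disk we claim that
\begin{equation}\label{eq:chi-laplace}
 \Delta_r\chi_\gamma\leq C+Ce^{4D}\Def_r+o(1).
\end{equation}
If $m_\gamma(0)<\frac34m_0$, then $\chi_\gamma$ vanishes for small $t$.
Otherwise $\gamma$ stays short, and it suffices to bound $\Delta_r$ of an
entry that realizes the minimum at $t=0$. Lemma~\ref{lem:md} handles the
first two entries. If the third realizes the minimum, then
$d_\gamma(0)<D$, so $f_\gamma(0)\leq\frac34D+1$. By Lemma~\ref{lem:f},
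$f_\gamma(t)\leq\frac34D+2$, and hence $d_\gamma(t)<D$. The third entry thus
equals $4\theta(f_\gamma-D/2)$ for small $t$, and \eqref{eq:f-laplace}
applies. The same argument and \eqref{eq:f-depth} show that
\begin{equation}\label{eq:shallow}
 d_\gamma(0)\leq D/5\quad\Longrightarrow\quad
 \chi_\gamma(t)=0\ \text{ for small }t .
\end{equation}

\emph{One threshold.}
Cut $X^*$ along a nonempty multicurve, and let $S$ be the component
containing the puncture. Let $\partial S$ be the set of cut curves adjacent
to $S$. Let $|S|\leq3g-3$ be the number of interior curves in a pants
decomposition of $S$. For a small $\varepsilon_0$ depending on $g$, define
\[
 V^D=\sum_S\varepsilon_0^{|S|}\min_{\gamma\in\partial S}\chi_\gamma ,
\]
where the sum runs over all such $S$ up to isotopy. Locally at most
$2^{3g-2}$ terms are nonzero. An essential annulus in $X^*$ is essential in
$X$, so $V^D\leq C\mm(X)$. By \eqref{eq:chi-laplace},
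\begin{equation}\label{eq:VD-all}
 \Delta_rV^D\leq C+Ce^{4D}\Def_r+o(1).
\end{equation}

Call $D$ \textbf{regular} for $(X,q,x)$ if no short curve has
$D/5<d_\gamma<2D$. Call a short curve \textbf{deep} if $d_\gamma\geq2D$.
Suppose that, at $t=0$, the threshold $D$ is regular, a deep curve exists,
and $x$ has distance at least $\delta$ from the zeros. Let $S_0$ be the
component containing the puncture after cutting along all deep curves.

Let $\gamma\in\partial S_0$, and let $P\subset S_0$ be a piece adjacent to
$\gamma$. Either $P$ is adjacent to the cusp, or it is adjacent to a short
curve inside $S_0$, which has depth at most $D/5$. By
Lemma~\ref{lem:collar}\ref{it:root} or \ref{it:adjacent}, respectively,
\[
 d_\gamma\leq C_1m_\gamma+D/5 ,
\]
where $C_1$ depends only on $g$. Since $d_\gamma\geq2D$, we get
$C_1m_\gamma\geq\frac9{10}d_\gamma$. In particular $m_\gamma$ is large, so
$\theta(m_\gamma-m_0)\geq m_\gamma/2$. Fix $\Lambda=3C_1$. Then the second
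entry of \eqref{eq:chi} realizes the minimum, and Lemma~\ref{lem:md} gives
\[
 \Delta_r\min_{\gamma\in\partial S_0}\chi_\gamma\leq-1+\Def_r+o(1).
\]

By \eqref{eq:shallow}, any other term that does not vanish for small $t$
comes from a subsurface $S$ bounded by deep curves. Then $S\supset S_0$,
and some curve of $\partial S_0$ is interior to $S$. Hence $|S|>|S_0|$.
Choose $\varepsilon_0$ so that $2^{3g-2}C\varepsilon_0\leq\frac12$, with $C$
as in \eqref{eq:chi-laplace}. We conclude that
\begin{equation}\label{eq:VD-thin}
 \Delta_rV^D\leq-\tfrac12\varepsilon_0^{3g-3}+Ce^{4D}\Def_r+o(1).
\end{equation}

\emph{Averaging the thresholds.}
Put $D_j=10^jD$ and
\[
 V=\frac1J\sum_{j=1}^JV^{D_j}.
\]
Then \eqref{eq:barrier-all} follows from \eqref{eq:VD-all}, with
$B=Ce^{4D_J}$. The intervals $(D_j/5,2D_j)$ are disjoint, so at most $3g-2$
of the $D_j$ fail to be regular.

Take $M=2+2e^{2D_J}$. If $\mm(X)\geq M$, then $X$ contains an essential
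annulus of modulus $2e^{2D_J}$, and one half of it avoids $x$. By
\eqref{eq:depth}, its core is deep for every $D_j$. So \eqref{eq:VD-thin}
holds for all but $3g-2$ indices. Choosing $J$ large in terms of $g$ gives
\eqref{eq:barrier-thin} with $c_*=\frac14\varepsilon_0^{3g-3}$.
\end{proof}

\section{A characterization of Teichm\"uller totally geodesic submanifolds}
\label{sec:characterization}

We now prove Theorem~\ref{thm:splitting}. Until the last paragraph of this
section, assume \ref{it:split}, with $A\geq1$.

We may suppose that $n=0$. Indeed, if $n>0$, choose a finite regular cover
$p:X'\to X$ of degree $d$, ramified to order three exactly over the marked
points. It induces a holomorphic isometric embedding
$\T_{g,n}\to\T_{g'}$, with $g'\geq2$, that sends Teichm\"uller disks to
Teichm\"uller disks. Its cotangent map is the trace $p_*$, which has norm
one and has the isometric right inverse $d^{-1}p^*$. Replace $\kappa$ and
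$\beta$ by $\kappa p_*$ and $d^{-1}p^*\beta$. This changes neither $|\eta|$
nor $\|\beta\eta\|$. Since $\mm(X)\leq d\,\mm(X')$, the growth condition
persists.

\subsection{The norm of the splitting}

Completeness enters through the following lemma.

\begin{lemma}\label{lem:charts}
For every $M'$ there is $C'$ such that each $b\in N$ with
$\mm(\iota(b))\leq M'$ is the center of a holomorphic chart $u$, with image
$\{|u|<2\}$, in which the Teichm\"uller and Euclidean norms agree up to a
factor $C'$.
\end{lemma}

\begin{proof}
All bounds in this proof depend on $M'$ but not on $b$. By compactness of
$\{\mm\leq M'\}$ in $\M_g$, there is a coordinate unit ball
$O\subset\C^{3g-3}$ centered at $\iota(b)$ on which $\mm$ is bounded and the
two norms are uniformly comparable. The transpose $\beta^\vee$ is bounded
on $\iota^{-1}(O)$.

Regard $u\in d\iota(T_bN)$ as a constant vector field on $O$. Then
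$\beta^\vee u$ is a holomorphic vector field on $\iota^{-1}(O)$ whose norm
is at most a constant times $|u|$. By completeness, its integral curve from
$b$ exists up to time one, for all $u$ in a ball of definite radius. Let
$E(u)$ be the endpoint. The map $\iota\circ E$ is bounded and holomorphic,
and its derivative at $0$ is the inclusion. By the Cauchy estimates, it is
a uniformly bi-Lipschitz embedding on a smaller ball of definite radius.
Rescaling $E^{-1}$ gives the chart.
\end{proof}

\begin{proposition}\label{prop:norm}
We have $\|\beta\eta\|=|\eta|$ for every $\eta\in T^*N$.
\end{proposition}

\begin{proof}
The function $U(\eta)=\log(\|\beta\eta\|/|\eta|)$ is continuous on the
projectivized cotangent bundle of $N$, and $0\leq U\leq A\log\mm$. Suppose
that $U(\eta_*)>0$ for some $\eta_*$.

\emph{Choice of constants.}
Put $\widehat\mm=m_0+3+\sum_\gamma\theta(m_\gamma-m_0)$, where the sum runs
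over curves on the closed surface. Then $\widehat\mm\geq\mm$. By
Lemma~\ref{lem:md}, after enlarging $C_*$, we have
$\Delta_r\widehat\mm\leq C_*$ on every test disk. Put
\[
 \tau=\frac{c_*}{8C_*},\qquad R=1+\frac{C_*}{\tau},\qquad
 L(a)=\sup\,(U-a\,\widehat\mm)\leq A\log(A/a).
\]
This bound on $L$ implies that there is a sequence $\varepsilon\to0$ with
\begin{equation}\label{eq:doubling}
 L(\tau\varepsilon)-L(R\tau\varepsilon)\leq A\log R+1 .
\end{equation}
We use only these values of $\varepsilon$. Set $W_*=2A\log R+4$.

The $\delta$-neighborhood of the zeros of a holomorphic quadratic
differential has area at most $6\pi(g-1)\delta^2$. Fix $\delta$ with
\begin{equation}\label{eq:delta}
 6\pi(g-1)\delta^2e^{W_*}\leq\frac{c_*}{2(C_*+c_*)},
\end{equation}
and let $V,B,M$ be given by Proposition~\ref{prop:barrier}. They do not
depend on $\varepsilon$. We may assume $\varepsilon\leq1$ and
$\varepsilon B\leq\frac14$.

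\emph{The penalized norm.}
For $q=\beta\eta$, define
\[
 W=-\log\int_Xe^{-\varepsilon V(X,q,x)}\,\frac{|q|}{\|q\|},\qquad
 \Phi=U-\tfrac12W-\tau\varepsilon\,\widehat\mm .
\]
Since $0\leq W\leq\varepsilon C_*\widehat\mm$, we have
$\sup\Phi\geq L(R\tau\varepsilon)$. Also
$\Phi\leq L(\tau\varepsilon)-\frac12W$. By \eqref{eq:doubling}, $W\leq W_*$
on the set $\{\Phi\geq\sup\Phi-1\}$. On this set $\mm$ is also bounded, by
some $M'$ depending on $\varepsilon$. Let $C'$ be given by
Lemma~\ref{lem:charts}, and choose $0<\varepsilon'\leq\varepsilon$ with
$\varepsilon'C'^2\leq c_*\varepsilon/16$.

Take a point where $\Phi>\sup\Phi-\varepsilon'$, and let $u$ be the chart
centered at its base point. The maximum of $\Phi-\varepsilon'|u|^2$ over
$|u|\leq1$ is attained at a covector $\eta$ with $|u|<1$ and
\begin{equation}\label{eq:near-max}
 \Phi(\eta)>\sup\Phi-\varepsilon' .
\end{equation}
Normalize $\|\beta\eta\|=1$, and let $\eta_t$ and $q_t$ be given by
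Lemma~\ref{lem:comparison}.

\emph{The maximum principle.}
Consider the probability measure $\nu'=e^{W_0-\varepsilon V_0}\nu$ on $X$.
It satisfies $\nu'\leq e^{W_*}\nu$. Jensen's inequality gives
\begin{align*}
 \log\|q_t\|-W_t+W_0
 &=\log\int e^{-\varepsilon(V_t-V_0)}\|q_t\|\rho_t\,d\nu'\\
 &\geq\int\Bigl(\log\bigl(\|q_t\|\rho_t\bigr)
 -\varepsilon(V_t-V_0)\Bigr)d\nu' .
\end{align*}
By Lemma~\ref{lem:variation}\ref{it:pointwise},
\[
 \Delta_r\bigl(\log\|q_t\|-W_t\bigr)
 \geq-1-\varepsilon\int\Delta_rV\,d\nu'-o(1).
\]
Now write
\[
 \Phi=\tfrac12\log\|q\|+\tfrac12\bigl(\log\|q\|-W\bigr)-\log|\eta|
 -\tau\varepsilon\,\widehat\mm .
\]
At the maximum, $\Delta_r(\Phi-\varepsilon'|u|^2)\leq0$. Insert the last
estimate, Lemma~\ref{lem:variation}\ref{it:area} and
Lemma~\ref{lem:comparison}. The constants $-\frac12,-\frac12,+1$ cancel,
and we obtain
\begin{equation}\label{eq:maximum}
 (1-o(1))\,\Def_r\leq\varepsilon\int\Delta_rV\,d\nu'
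 +\tfrac38c_*\varepsilon+o(1).
\end{equation}

If $\mm(X)\geq M$, then Proposition~\ref{prop:barrier} and
\eqref{eq:delta} give
\[
 \int\Delta_rV\,d\nu'\leq-\tfrac12c_*+B\Def_r+o(1).
\]
Then \eqref{eq:maximum} yields
$\frac12\Def_r\leq-\frac18c_*\varepsilon+o(1)$, which is impossible.
Therefore $\mm(X)<M$. By \eqref{eq:barrier-all}, \eqref{eq:maximum} and
Lemma~\ref{lem:variation}\ref{it:first},
\[
 \int|\dot a|^2\,d\nu\leq8(C_*+c_*)\,\varepsilon .
\]
Let $\varepsilon\to0$. Lemmas~\ref{lem:compact} and \ref{lem:comparison}
show that $|\eta|\to1$, that is, $U(\eta)\to0$. But \eqref{eq:near-max}
gives
\[
 U(\eta)\geq\Phi(\eta)\geq\Phi(\eta_*)-\varepsilon
 \longrightarrow U(\eta_*)>0,
\]
a contradiction.
\end{proof}

\subsection{From norm one to Teichm\"uller disks}

For algebraic submanifolds this step is \cite[Proposition~3.1]{HLZZ}. We
give the argument for complete immersions.

\begin{proof}[Proof of Theorem~\ref{thm:splitting}]
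\emph{\ref{it:split}$\Rightarrow$\ref{it:geodesic}.}
By Proposition~\ref{prop:norm}, $\beta\eta$ is the lift of least norm. This
proves uniqueness. On the test disks of Lemma~\ref{lem:comparison} we now
have $\|q_t\|=|\eta_t|$, so $\Def_r\to0$ and $\dot a=0$ by
Lemma~\ref{lem:variation}. Since also $\mu=\overline q/|q|$, the family
$(X_t,q_t)$ is tangent to the Teichm\"uller disk of $q$ in the space of
quadratic differentials. Thus the generator of the Teichm\"uller geodesic
flow is tangent to $\beta(T^*N\setminus0)$.

On a dense open subset of $T^*N$, the map $\beta$ locally takes values in a
single stratum, where this generator is smooth. For such $\eta$, an initial
segment of the geodesic of $\beta\eta$ lifts to $N$. Each point of $N$ has
a neighborhood $N'$ that $\iota$ embeds as a closed submanifold of an open
set $O\subset\T_g$. Teichm\"uller geodesics are real analytic, so
\begin{equation}\label{eq:continuation}
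 \text{a geodesic segment in $O$ with a subsegment in $\iota(N')$ lies in
 $\iota(N')$.}
\end{equation}
By \eqref{eq:continuation} and a passage to the limit, an initial segment
lifts for every $\eta$. A lift on $[0,s)$ extends to $s$ by completeness,
and beyond $s$ by \eqref{eq:continuation}. So the whole geodesic lifts.

If the class of $\overline\phi/|\phi|$ is tangent to $N$, then $\phi$ has
least norm in $\phi+\ker\kappa$, so $\phi=\beta\kappa\phi$. Hence every
geodesic tangent to $N$ lifts. For $b\in N$ this defines a map
$E:T_bN\to N$ with $\iota\circ E=\exp\circ\,d\iota$. Covering a lifted
segment by finitely many sets $N'$ and using \eqref{eq:continuation} shows
that $E$ is continuous. By Teichm\"uller's theorem, $\exp$ is a
homeomorphism, so $E$ is injective and proper. By invariance of domain and
connectedness of $N$, it is a homeomorphism. Therefore $\iota$ is a closed
embedding, and its image contains every Teichm\"uller disk tangent to it.

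\emph{\ref{it:geodesic}$\Rightarrow$\ref{it:split}.}
This direction is known and is not used below. On a Teichm\"uller disk, the
family $(dz+t\,d\overline z)^2$ spans the image of a splitting of norm one.
If $\dim N\geq2$, then $N$ is algebraic by \cite[Theorem~1.1]{Wright}, and
the lift of least norm is linear and holomorphic by
\cite[Proposition~3.1 and Corollary~3.2]{BS}.
\end{proof}

\section{Orbit closures, relative periods, and finiteness}
\label{sec:finiteness}

We return to arbitrary $(g,n)$. Let $h$ be a moderate K\"ahler metric.

\subsection{The orthogonal splitting}

\begin{proof}[Proof of Theorem~\ref{thm:structure}\ref{it:teich} and
\ref{it:normal}]
The orthogonal projection onto $TN$ is parallel along $N$. The Levi-Civita
connection of $h$ is its Chern connection, so this projection is
holomorphic. By \eqref{eq:moderate}, its Teichm\"uller norm is at most
$\mm^{2A}$. Its transpose is therefore a splitting as in
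Theorem~\ref{thm:splitting}\ref{it:split}, which proves \ref{it:teich}. The
orthogonal complement of $TN$ is the annihilator of the image of $\beta$.
This image consists of the lifts of least norm, which are exactly the
differentials generating disks in $N$, together with zero.
\end{proof}

From now on $h$ is invariant under the mapping class group. The
differentials whose Teichm\"uller disks are totally geodesic for $h$ form a
closed $\GL$-invariant subset of the space of nonzero quadratic
differentials over $\M_{g,n}$. By \cite[Theorem~2.2]{EMM}, its intersection
with each stratum is a finite union of affine invariant submanifolds. As
usual, the theorem is applied to orientation covers, after a branched cover
that turns marked points into zeros. Let $\mathcal N$ be one of these
submanifolds, $\mathcal N_1$ its unit-area locus, and $\pi$ the projection
to moduli space. We will show that $\mathcal N$ is a single orbit.

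Let $(Y,\omega)$ be the orientation double cover of $(X,q)\in\mathcal N$,
which is disconnected if $q$ is a square. Let $\Sigma\subset Y$ be the
preimage of the zeros and marked points. In period coordinates,
$\mathcal N$ is locally $H\otimes\C$ for a subspace
$H\subset H^1(Y,\Sigma;\R)$ of anti-invariant classes. Put
\[
 H_0=\Bigl\{\xi\in H:\int_Y\xi\wedge\omega=0\Bigr\}.
\]
Then $\dim_\C\mathcal N=2+\dim_\R H_0$.

We recall the derivative of $\pi$. Let $\zeta\in H\otimes\C$, and represent
$d\pi(\zeta)$ by a smooth Beltrami differential $\mu$ that vanishes near the
zeros and marked points. Differentiating $\sqrt{q}$ as in
Section~\ref{sec:variation}, but without rescaling, shows that $\zeta$ is
the relative class of the closed form
\begin{equation}\label{eq:omega-dot}
 \dot\omega=\tfrac12\dot a\,\omega+\mu\,\omega ,
\end{equation}
where the two terms have types $(1,0)$ and $(0,1)$. This form is smooth on
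$Y$ and holomorphic off the support of $\mu$. Indeed, since we stay in a
stratum, it is $O(z^{k/2-1})\,dz$ at an unmarked zero of order $k\geq1$, and
$O(z^{k/2})\,dz$ at a marked point of order $k\geq-1$.

\subsection{An invariant norm}

Call $\xi$ \textbf{relative} if its absolute periods vanish. In that case
let $|\xi|$ be the largest absolute value of $\xi$ on a path between points
of $\Sigma$.

\begin{lemma}\label{lem:invariant}
Every $\xi\in H_0$ is relative, and there is a constant $C$ such that
$\|d\pi(\xi)\|_h\leq C|\xi|$ on all of $\mathcal N_1$.
\end{lemma}

\begin{proof}
If $\xi\in H_0$ and $d\pi(\xi)=0$, we may take $\mu=0$ in
\eqref{eq:omega-dot}. Then $\dot\omega$ is a holomorphic form with real
periods, so $\xi=0$. Thus $\|d\pi(\xi)\|_h$ is a continuous norm on the
bundle $H_0$. We show that it is preserved by parallel transport along the
Teichm\"uller flow.

Let $\lambda(\zeta)=q(d\pi(\zeta))$ be the Liouville form, a holomorphic
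$1$-form on $\mathcal N$. By \eqref{eq:omega-dot}, $\lambda(\zeta)$ is a
constant multiple of $\int_Y\zeta\wedge\omega$. Hence
$\lambda(\xi)=\lambda(i\xi)=0$ for $\xi\in H_0$. Also
$d\lambda(\xi,i\xi)=0$, since $d\lambda$ has type $(2,0)$.

Let $\Omega$ be the pullback to $\mathcal N_1$ of the K\"ahler form, and let
$\Theta$ generate the Teichm\"uller flow. We have $\lambda(\Theta)=1$. By
Theorem~\ref{thm:structure}\ref{it:normal}, the orthogonal complement of
$d\pi(\Theta)$ is $\ker q$. Therefore
$\Omega(\Theta,\cdot)=c\operatorname{Im}\lambda$ for a smooth real function
$c$. As $\Omega$ is closed, Cartan's formula gives
\[
 (\mathcal L_\Theta\Omega)(\xi,i\xi)
 =d\bigl(c\operatorname{Im}\lambda\bigr)(\xi,i\xi)=0 .
\]
The flow preserves $H_0$ and sends the pair $(\xi,i\xi)$ to
$(e^s\xi,e^{-s}i\xi)$. Hence $\Omega(\xi,i\xi)=\|d\pi(\xi)\|_h^2$ is
invariant, as claimed.

By Poincar\'e recurrence for the affine measure on $\mathcal N_1$, all
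Lyapunov exponents of the image of $H_0$ in absolute cohomology vanish. But
Filip proved that the absolute part of the tangent space of an affine
invariant submanifold has no zero exponent
\cite[Corollary~1.7]{Filip}. So $H_0$ consists of relative classes.

Finally, $\max_{|\xi|\leq1}\|d\pi(\xi)\|_h$ is a continuous function on
$\mathcal N_1$ invariant under the flow. The flow is ergodic for the affine
measure, which has full support, so this function is constant.
\end{proof}

\subsection{Excluding relative deformations}

\begin{lemma}\label{lem:rel}
We have $H_0=0$.
\end{lemma}

\begin{proof}
Suppose that $0\neq\xi\in H_0$.

\emph{A collapsing path.}
We construct a path $(X_s,q_s)\in\mathcal N_1$, $0<s\leq s_0$, whose
velocity in period coordinates is one of $\pm\xi,\pm i\xi$. For some $c>0$,
it has the following properties:
\begin{enumerate}
\item closed regular geodesics have length at least $c$, and saddle
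connections have length at least $cs$;
\item some saddle connection $\alpha_s$ on $Y_s$ has length tending to
zero, while $\xi(\alpha_s)$ is a nonzero constant.
\end{enumerate}
By \cite{SW}, $\mathcal N_1$ contains a horizontally periodic surface. Note
that adding a relative class to the periods preserves the area.

Suppose first that $\xi$ is nonzero on some horizontal saddle connection.
Adding real multiples of $\xi$ preserves the heights and circumferences of
the horizontal cylinders, and changes the lengths of the horizontal saddle
connections linearly. Move in a direction in which one of these lengths
decreases, and let $s$ be the time remaining until the first one vanishes.
Every nonhorizontal saddle connection or closed geodesic crosses a
cylinder, so both properties hold.

Otherwise, $\xi$ takes a single value $\xi_j$ on all saddle connections
crossing the $j$th cylinder upwards, and some $\xi_j$ is nonzero. Adding
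real multiples of $i\xi$ changes only the heights, at the rates $\xi_j$.
Move in a direction in which some height decreases, and let $s$ be the time
remaining until the first one vanishes. After an initial horizontal shear,
one collapsing cylinder is crossed by a vertical saddle connection, which
we take as $\alpha_s$. The sum of the $\xi_j$ along a nonhorizontal closed
regular geodesic is zero. So such a geodesic crosses a cylinder that does
not collapse. Again both properties hold.

\emph{Convergence in Teichm\"uller space.}
By \cite[\S4]{Minsky}, see also \cite[\S5]{CRS}, a large $m_\gamma$ is
comparable to the modulus of a flat or an expanding annulus with core
$\gamma$. On a surface of unit area, an expanding annulus has modulus at
most $C\log(2+1/\ell)$, where $\ell$ is the flat length of $\gamma$. By (i),
flat cylinders have modulus at most $c^{-2}$. Hence
$\mm(X_s)\leq C\log(1/s)$ for small $s$. By Lemma~\ref{lem:invariant} and
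\eqref{eq:moderate},
\[
 \|\partial_sX_s\|_{\Teich}\leq C\,\mm(X_s)^A\leq C\log^A(1/s).
\]
This is integrable, so $X_s$ converges to some $X_0\in\T_{g,n}$. The same
inequality then shows that $\|\partial_sX_s\|_{\Teich}$ is bounded.

\emph{The contradiction.}
Along a sequence $s\to0$, the differentials $q_s$ converge to some
$q_0\neq0$, and the projections of $\alpha_s$ shrink to a point $y\in X_0$.
Choose small coordinate disks in the nearby fibers around $y$, the zeros of
$q_0$, and the marked points. Beltrami differentials supported outside
these disks span the tangent space. So $\partial_sX_s$ has uniformly
bounded smooth representatives $\mu_s$ that vanish on the disks.

Since $\xi$ is relative, the form \eqref{eq:omega-dot} is exact, say
$\dot\omega=dF_s$. By Stokes' theorem,
\[
 \int_{Y_s}|\partial F_s|^2=\int_{Y_s}|\overline\partial F_s|^2
 =\int_{Y_s}|\mu_s\omega|^2\leq C .
\]
The function $F_s$ is holomorphic over the disk $\{|z|<1\}$ around $y$, and
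$\alpha_s$ lies over $\{|z|<r_s\}$, where $r_s\to0$. Let $l_s(r)$ be the
length of the image under $F_s$ of the preimage of the circle $|z|=r$. The
length--area inequality gives $\int_{r_s}^1l_s(r)^2\,dr/r\leq C$. We can
therefore choose radii $r\in(r_s,1)$, avoiding branch points, with
$l_s(r)\to0$.

The preimage of the circle has at most two components. By the argument
principle, $F_s$ maps the preimage of $\{|z|\leq r\}$ into a union of two
disks of radius $l_s(r)$. As $\alpha_s$ is connected,
\[
 |\xi(\alpha_s)|=\Bigl|\int_{\alpha_s}dF_s\Bigr|\leq4\,l_s(r)
 \longrightarrow0,
\]
contrary to (ii).
\end{proof}

\subsection{Finiteness conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:structure}\ref{it:curve} and
Theorem~\ref{thm:finiteness}]
Let $N$ be complete and totally geodesic for $h$. By
Theorem~\ref{thm:structure}\ref{it:teich}, it is a closed Teichm\"uller
totally geodesic submanifold. If $\dim N\geq2$, then it covers one of
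finitely many closed algebraic subvarieties by
\cite[Theorems~1.1 and 1.2]{Wright}.

If $\dim N=1$, then $N$ is the Teichm\"uller disk of a differential in one
of the finitely many submanifolds $\mathcal N$ above. By
Lemma~\ref{lem:rel}, each $\mathcal N$ has complex dimension two. It is
thus a single $\GL$-orbit, and its unit-area locus has finite volume. Its
projection to $\M_{g,n}$ is a Teichm\"uller curve.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:germs}]
Both metrics are invariant, real analytic, and bi-Lipschitz to the
Teichm\"uller metric \cite{Yeung}. In a complete real-analytic Riemannian
manifold, every totally geodesic germ extends to a complete immersed
totally geodesic submanifold \cite{Hermann}. The tangent spaces of the
extension are parallel translates of each other, so it is complex if the
germ is. Now apply Theorems~\ref{thm:finiteness} and \ref{thm:structure}.
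The last assertion follows from \cite[Theorem~1.1]{Jia}.
\end{proof}

\appendix
\section{Two lemmas on flat metrics}\label{app:flat}

\begin{lemma}\label{lem:normal}
Fix $g\geq2$. For $X\in\T_g$, $0\neq q\in Q(X)$, and an injective
holomorphic map $j:\D\to X$, write $j^*q=\varphi\,dz^2$. The functions
$\varphi\big/\int_{|z|<1/2}|\varphi|$ form a relatively compact family for
locally uniform convergence. In particular, no limit of them is
identically zero.
\end{lemma}

\begin{proof}
Let $dA$ be the hyperbolic area form and put $u=\log(|q|/dA)$. The measure
$\Delta u$ has total variation bounded in terms of $g$. For $a<b$, the
truncation $u_{a,b}=\min(\max(u,a),b)$ therefore satisfies
\[
 \int_X|\nabla u_{a,b}|^2=-\int_X(u_{a,b}-a)\,\Delta u\leq C(b-a).
\]
Fix $\frac12<r<1$, and let $c$ be a median of $u\circ j$ on $r\D$. Apply the
Sobolev--Poincar\'e inequality in $L^4$ to $u_{c,c+L}\circ j$ and
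$u_{c-L,c}\circ j$. Since the Dirichlet integral is conformally invariant,
the subset of $r\D$ where $|u\circ j-c|\geq L$ has area at most
$C_rL^{-2}$. Thus $u\circ j-c$ is bounded in $L^1(r\D)$.

The map $j$ lifts to a univalent self-map of $\D$ fixing $0$. By the Schwarz
lemma and Koebe's distortion theorem, the logarithm of the density of
$j^*dA$ has bounded oscillation on $r\D$. So $\log|\varphi|-c'$ is bounded in
$L^1(r\D)$ for some constant $c'$. The sub-mean value inequality bounds
$e^{-c'}|\varphi|$ on compact subsets of $r\D$, and Jensen's inequality
bounds $e^{-c'}\int_{|z|<1/2}|\varphi|$ from below. Montel's theorem
completes the proof.
\end{proof}

\begin{lemma}\label{lem:length}
Let $(X_t,q_t)$ be a holomorphic family, over a disk, of nonzero
holomorphic quadratic differentials on closed surfaces of genus at least
two. Let $\ell(t)$ be the flat length of a nontrivial free homotopy class.
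Then $\log\ell$ is subharmonic.
\end{lemma}

\begin{proof}
Flat length is positive and depends continuously on the differential
\cite{DLR}. The orders of the zeros of $q_t$ are locally constant outside a
discrete set, and such a set is removable for continuous subharmonic
functions. So let $t_0$ lie outside it. It suffices to find holomorphic
functions $Z_i$ near $t_0$ such that
\begin{equation}\label{eq:minorant}
 \ell(t)\geq\sum_i|Z_i(t)|,\qquad\text{with equality at }t_0,
\end{equation}
because $\log\sum|Z_i|$ is subharmonic.

If the class contains a regular closed geodesic of $q_{t_0}$, this geodesic
persists, and $\ell(t)$ is the modulus of its period. Otherwise the geodesic
is unique and is a chain of saddle connections. At each vertex the angles
on the two sides are at least $\pi$, and their sum is at least $3\pi$. Call
the vertex a \emph{corner} if both exceed $\pi$. Push the geodesic off each
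remaining vertex, towards the side with angle $\pi$. The corners divide the
resulting curve into arcs; if there are none, we keep it as one closed
curve. Let $Z_i(t)$ be the integral of $\sqrt{q_t}$ over the $i$th arc,
with endpoints following the zeros. The saddle connections along one arc
all point in the same direction, so $\ell(t_0)=\sum|Z_i(t_0)|$.

By uniqueness and the Arzel\`a--Ascoli theorem, the geodesics for $t$ near
$t_0$ are uniformly close to the geodesic for $t_0$. Consider a small cone
neighborhood of a vertex. A geodesic in a cone can avoid the apex only on a
side where it subtends an angle less than $\pi$. Hence the nearby geodesics
pass through every corner. At each other vertex they pass either through
it or on the side chosen above. The part between consecutive corners
therefore has period $Z_i(t)$, and length at least $|Z_i(t)|$. This proves
\eqref{eq:minorant}.
\end{proof}

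\end{document}
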